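\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bo}{\bar\omega}

\begin{document}

\title[Singularity types and blow-up rates near singular fibers]{Singularity Types and Curvature Blow-up Rates of the K\"ahler-Ricci Flow near Singular Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold with semi-ample canonical line bundle. We prove that the normalized K\"ahler-Ricci flow has bounded curvature near a fiber of the semi-ample fibration if and only if the reduced fiber is a finite \'etale quotient of a complex torus. On every other fiber the maximal curvature at time $t$ is at least $ce^t$. We also prove that the curvature on $X$ never exceeds $e^{C(1+t)^2}$, and that it grows at most exponentially if $X$ is of general type or has Kodaira dimension at most two.
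\end{abstract}

\maketitle

\section{Introduction}

On a connected compact K\"ahler manifold $(X,\omega_0)$ of dimension $n$, consider the normalized K\"ahler-Ricci flow
\begin{equation}\label{nkrf}
\partial_t\omega=-Ric(\omega)-\omega,\qquad\omega(0)=\omega_0.
\end{equation}
We assume throughout that $K_X$ is semi-ample, so the solution exists for all $t\ge0$ \cite{TiZ}. Since Cao's theorem \cite{C} covers Kodaira dimension zero, we also assume $\kappa:=kod(X)\ge1$. Let
\[f:X\to X_{can}\subset\mathbb{CP}^N\]
be the semi-ample fibration, and let $V$ consist of the singular points of $X_{can}$ and the critical values of $f$. We give each fiber $X_y=f^{-1}(y)$ its \emph{reduced} structure and call it regular if $y\notin V$. A singular fiber may be reducible, and its dimension may exceed $m:=n-\kappa$.

\begin{defn}[Fong-Y.~Zhang \cite{FY}]
The flow is of \emph{type III on $X_y$} if $|Rm(\omega(t))|_{\omega(t)}$ is bounded on $U\times[0,\infty)$ for some neighborhood $U$ of $X_y$. Otherwise it is of \emph{type IIb on $X_y$}.
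\end{defn}

Regular fibers are understood. The flow is of type III on such a fiber exactly when the fiber is a finite quotient of a torus \cite{FZ,HT,ToZ}, and otherwise the blow-up rate is $e^t$ \cite[Theorem 1.10]{FY}. For singular fibers, Tosatti-Y.G.~Zhang \cite{ToZ} showed that a rational curve forces type IIb. Fong-Y.~Zhang \cite[Theorems 1.4 and 1.6]{FY} proved that the type on $X_y$ is independent of $\omega_0$. More precisely, a curvature bound $\tau(t)$ for one solution near $X_y$ gives the bound $e^{C\tau(t)}$ for any other. Independence of the global type is due to Y.~Zhang \cite{Zy17}, and to Wondo-Z.~Zhang \cite{WZ} when $K_X$ is only nef. Very recently, Y.~Zhang \cite{Zy26} characterized the manifolds with a global type III solution when $X$ is projective, when $\kappa=1$, and when $n=3$. These works leave open the following questions from \cite[Question 1.2 and Remark 1.9]{FY}.

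\begin{ques}
\begin{itemize}
\item[(1)] Which property of a singular fiber determines its singularity type?
\item[(2)] How fast does the curvature blow up at a singular fiber of type IIb?
\end{itemize}
\end{ques}

Our first theorem answers (1) completely and gives a lower bound in (2). We count a point as a torus.

\begin{thm}\label{class}
For any solution of \eqref{nkrf} and any $y\in X_{can}$, the following are equivalent.
\begin{itemize}
\item[(a)] The flow is of type III on $X_y$.
\item[(b)] $\liminf_{t\to\infty}e^{-t}\sup_{X_y}|Rm(\omega(t))|_{\omega(t)}=0$.
\item[(c)] $X_y$ is biholomorphic to a finite \'etale quotient of a complex torus.
\item[(d)] For some neighborhood $W$ of $y$ there is a finite \'etale cover $\hat U\to f^{-1}(W)$ such that the Stein factorization $\hat f:\hat U\to\hat W$ of $\hat U\to W$ is a submersion onto a manifold, with torus fibers.
\end{itemize}
If these conditions fail, there is $c>0$ such that for every $t\ge0$ the bisectional curvature of $\omega(t)$ is at least $ce^t$ somewhere on $X_y$, and at most $-ce^t$ somewhere on $X_y$.
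\end{thm}

The rate $e^t$ cannot be improved, since it is attained on regular fibers. As a consequence we remove the projectivity assumption from \cite[Theorem 1.1]{Zy26}.

\begin{cor}\label{global}
The flow has bounded curvature on $X\times[0,\infty)$ if and only if $X$ has a finite \'etale cover whose semi-ample fibration is a submersion onto a manifold, with torus fibers. Otherwise $\sup_X|Rm(\omega(t))|_{\omega(t)}\ge ce^t$ for all $t\ge0$.
\end{cor}

The upper bounds need no curvature hypothesis on any solution. Let $\omega_{WP}$ be the Weil-Petersson form of the regular fibers, recalled in Section \ref{sect:fiber}.

\begin{thm}\label{upper}
For any solution of \eqref{nkrf} there is a constant $C$ such that
\begin{equation}\label{quasi}
\sup_X|Rm(\omega(t))|_{\omega(t)}\le e^{C(1+t)^2}\qquad\text{for all }t\ge0.
\end{equation}
Moreover, $|Rm(\omega(t))|_{\omega(t)}\le e^{C(1+t)}$ on a fixed neighborhood of $X_y$ in each of the following cases:
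\begin{itemize}
\item[(i)] $\omega_{WP}\equiv0$, which holds if $\kappa=n$ or if all regular fibers are isomorphic;
\item[(ii)] $y$ is a smooth point or a quotient singularity of $X_{can}$.
\end{itemize}
In particular, the bound $e^{C(1+t)}$ holds on all of $X$ if $\kappa\le2$ or $n\le3$.
\end{thm}

Together the two theorems improve the bound $e^{C\tau}$ of \cite{FY} at every fiber.

\begin{cor}\label{relative}
Suppose that one solution $\tilde\omega(t)$ satisfies $\sup_{X_y}|Rm(\tilde\omega(t))|_{\tilde\omega(t)}\le\tau(t)$, where $\tau\ge1$ is any function. Then every solution $\omega(t)$ satisfies, near $X_y$,
\[|Rm(\omega(t))|_{\omega(t)}\le e^{C(1+\log\tau(t))^2}.\]
In cases \textup{(i)} and \textup{(ii)} of Theorem \ref{upper}, it satisfies $|Rm(\omega(t))|_{\omega(t)}\le C\tau(t)^C$.
\end{cor}

\begin{rem}
We do not determine the exact rate at a singular fiber, nor whether it is independent of $\omega_0$ up to a constant factor. We also do not know whether the square in \eqref{quasi} is needed.
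\end{rem}

\begin{rem}
Estimate \eqref{quasi} and case (i) use the H\"older continuity of the limiting potential, proved in the recent preprint of Lee-Tosatti-J.~Zhang \cite{LTZ} following \cite{GKSS}. Theorem \ref{class}, Corollary \ref{global} and case (ii) do not use it.
\end{rem}

The link between type III solutions and nefness of $T_X$ on the fibers appears in \cite[Proposition 2.1]{Zy26}. The structure theory used there is H\"oring's \cite{Ho}, which needs projectivity or equidimensionality. We avoid both by studying the leading Taylor terms, along a single fiber, of functions from the base. For the upper bounds, we control the curvature by the uniform distance from the potential of the unnormalized flow to a plurisubharmonic (psh) function. We then show that this distance is at most quadratic in $t$.

Section \ref{sect:basic} collects known estimates, and Section \ref{sect:lower} proves the lower bound. Section \ref{sect:local} contains two local estimates. Theorem \ref{class} and Corollary \ref{global} are proved in Section \ref{sect:flat}. Section \ref{sect:fiber} treats potentials on degenerating regular fibers, and Section \ref{sect:rate} proves Theorem \ref{upper} and Corollary \ref{relative}.

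\section{Basic estimates and cut-off functions}\label{sect:basic}

Write $Y=X_{can}$. We usually omit pullbacks from the notation, and $|E|$ denotes the $\omega_0^n$-measure of $E\subset X$. Constants $C$ may depend on $X$, $\omega_0$ and fixed neighborhoods, but never on time.

Let $\chi$ be the multiple of the Fubini-Study form with $f^*\chi\in2\pi c_1(K_X)$, and let $\Omega$ be a volume form with $\ddb\log\Omega=\chi$. Put $s=e^t\ge1$ and $\bo(s)=s\,\omega(t)$. Then $\partial_s\bo=-Ric(\bo)$, and
\begin{equation}\label{flow}
\bo=\omega_0+(s-1)\chi+\ddb\bar\varphi,\qquad\partial_s\bar\varphi=\log\frac{\bo^n}{s^\kappa\Omega},\qquad\bar\varphi(1)=0.
\end{equation}
Here $\varphi=\bar\varphi/s$ is the usual normalized potential. The estimates of Song-Tian \cite{ST16} (and of Z.~Zhang \cite{Zz} if $\kappa=n$) read
\begin{equation}\label{ST}
|\bar\varphi|\le Cs,\qquad|\partial_s\bar\varphi|\le C,\qquad s\chi\le C\bo.
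\end{equation}
In particular, $\bo^n$ is uniformly comparable to $s^\kappa\omega_0^n$.

For $y\in Y$, let $W'\subset\subset W$ be small connected neighborhoods such that $\chi=\ddb\sigma$ on $W$, with $\sigma$ smooth and bounded. Set $U=f^{-1}(W)$, $U'=f^{-1}(W')$ and $\Phi_s=\bar\varphi+(s-1)\sigma$. On $U$ we have
\begin{equation}\label{Phi}
\bo=\omega_0+\ddb\Phi_s,\qquad|\Phi_s|\le Cs,\qquad|\partial_s\Phi_s|\le C.
\end{equation}
As in \cite[Lemma 2.1]{FY}, pulling back a cut-off function from $\mathbb{CP}^N$ gives $\eta:X\to[0,1]$, compactly supported in $U$ and equal to $1$ on $U'$. By \eqref{ST},
\begin{equation}\label{cut}
\sqrt{-1}\partial\eta\wedge\bar\partial\eta\le Cs^{-1}\bo,\qquad\pm\ddb\eta\le Cs^{-1}\bo.
\end{equation}

We use two further results.

\begin{thm}[{Sherman-Weinkove \cite[Theorem 1.1]{ShW}}]\label{SW}
Suppose $\partial_s\bo=-Ric(\bo)$ and $K^{-1}\omega_E\le\bo\le K\omega_E$ on a Euclidean ball, during a time interval of length $1/2$. Then $|Rm(\bo)|_{\bo}\le CK^4$ at the final time on the concentric ball of half the radius. The constant depends only on $n$ and the radius.
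\end{thm}

\begin{thm}[{Ko\l odziej's estimate, in the form of \cite[Theorem A]{DGG}}]\label{Kol}
Let $(M,\theta)$ be compact K\"ahler. Let $\nu$ be a smooth probability measure with $\int e^{\alpha(\sup\psi-\psi)}d\nu\le A$ for all $\theta$-psh functions $\psi$. If the normalized volume form of a K\"ahler metric $\theta+\ddb\phi$ equals $H\nu$ with $\|H\|_{L^2(\nu)}\le A$, then $\osc\phi\le C(\dim M,\alpha,A)$.
\end{thm}

\section{Curvature lower bounds on fibers}\label{sect:lower}

We call a vector bundle on $X_y$ nef if its pullback to a K\"ahler resolution of each irreducible component is nef. We need the following facts on a connected compact K\"ahler manifold \cite[Section 1]{DPS}. Quotients, sums, tensor products, and symmetric and exterior powers of nef bundles are nef. A nonzero section of the dual of a nef bundle vanishes nowhere. If $E$ and $E^*$ are both nef, all real Chern classes of $E$ vanish.

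\begin{prop}\label{nef}
If $T_X|_{X_y}$ is nef, then $X_y$ is a finite \'etale quotient of an $m$-dimensional torus.
\end{prop}

\begin{proof}
Since $X_y$ is connected, the facts above give:
\begin{itemize}
\item[($*$)] a section of the dual of a nef bundle on $X_y$ vanishes either everywhere or nowhere.
\end{itemize}

\emph{Step 1: initial forms.} Let $0\ne h\in\mathcal O_{Y,y}$, viewed as a function near $X_y$. Let $\nu(h)$ be the minimum of $\ord_xh$ over $x\in X_y$. All derivatives of lower order vanish on $X_y$. Hence the Taylor terms of degree $\nu(h)$ define a holomorphic section $\mathrm{in}(h)$ of $\Sym^{\nu(h)}T^*_X|_{X_y}$. By ($*$) it vanishes nowhere, so $\ord_xh=\nu(h)$ for every $x\in X_y$.

Given finitely many $h_j\neq0$ vanishing at $y$, define
\[\mathcal A:T_X|_{X_y}\to\bigoplus_j\Sym^{\nu(h_j)-1}T_X^*|_{X_y},\qquad v\mapsto(\partial_v\,\mathrm{in}(h_j))_j.\]
Applying ($*$) to its exterior powers shows that $\mathcal A$ has constant rank $p$. Choose the $h_j$ so that $p$ is maximal, and fix $x\in X_y$. By maximality, the initial form at $x$ of every $h$ is a polynomial on the $p$-dimensional space $T_xX/\ker\mathcal A_x$.

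\emph{Step 2: $p\ge\kappa$.} Choose $w=(w_1,\dots,w_\kappa)$ in $\mathcal O_{Y,y}$ and coordinates $z$ at $x$ such that $\det(\partial w_i/\partial z_j)_{i,j\le\kappa}$ is not identically zero. Let $b$ be its order at $x$. For a polynomial $P$, the chain rule and Cramer's rule give
\[\ord_x(\partial_iP)(w)\ge\ord_xP(w)-1-b.\]
If $P\ne0$ has degree at most $k$, one of its derivatives of order at most $k$ is a nonzero constant. Therefore $\ord_xP(w)\le k(1+b)$. Filter the space of such polynomials by $\ord_xP(w)$. By Step 1, the graded pieces embed into spaces of homogeneous polynomials in $p$ variables. Thus
\[\binom{k+\kappa}{\kappa}\le\binom{k(1+b)+p}{p}\qquad\text{for all }k,\]
and $p\ge\kappa$.

\emph{Step 3.} The derivatives of $h_j$ of order $\nu(h_j)-1$ vanish on $X_y$, and their differentials at $x$ span the annihilator of $\ker\mathcal A_x$. So near $x$ the fiber lies in a submanifold of dimension $n-p\le m$. Every component of $X_y$ has dimension at least $m$. Hence $p=\kappa$, and $X_y$ is smooth with tangent bundle $\ker\mathcal A$.

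The normal bundle of $X_y$ is a quotient of $T_X|_{X_y}$. Through $\mathcal A^*$, its dual is a quotient of a sum of symmetric powers of $T_X|_{X_y}$. So both are nef. The bundle $T_X^*=\Lambda^{n-1}T_X\otimes K_X$ is also nef on $X_y$, because $K_X$ is torsion there. The Whitney formula now gives $c_1(X_y)=c_2(X_y)=0$. By Yau's theorem \cite{Yau}, $X_y$ carries a flat K\"ahler metric, so it is a finite \'etale quotient of a torus.
\end{proof}

\begin{prop}\label{lower}
If $X_y$ is not a finite \'etale quotient of a torus, then the last assertion of Theorem \ref{class} holds.
\end{prop}

\begin{proof}
By Proposition \ref{nef}, $T_X$ is not nef on the resolution $Z$ of some component of $X_y$. Since $T_X=\Lambda^{n-1}T_X^*\otimes K_X^{-1}$, neither is $T_X^*$. Hence there is $c>0$ such that neither bundle admits, on $Z$, a Hermitian metric with Griffiths curvature $\ge-c\,\omega_0\otimes\mathrm{Id}$.

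On $Z$ we have $\bo=\omega_0+\ddb\bar\varphi$. Suppose the bisectional curvature of $\bo(s)$ were at least $-c$ at all points of $X_y$. Multiplying the induced metric on $T_X$ by $e^{-c\bar\varphi}$ would then produce such a Hermitian metric. If it were at most $c$, the same would happen for $T_X^*$. The claim follows since $\omega(t)=e^{-t}\bo$.
\end{proof}

\section{Local metric and potential estimates near fibers}\label{sect:local}

We use the following consequence of the submean inequality. If $\Psi$ is continuous and psh, $q$ is smooth, and $q+\Psi$ has a local maximum at $x$, then $\ddb q\le0$ at $x$.

\begin{prop}\label{schwarz}
Let $s_0\ge2$. Suppose $|\Phi_{s_0}-\Psi|\le D$ on $U$ for some continuous psh function $\Psi$. Then
\begin{equation}\label{metric}
\omega_0\le Ce^{CD}\bo(s)\qquad\text{on }U'\times[s_0-\tfrac12,s_0].
\end{equation}
The same holds on a finite \'etale cover of $U$. Consequently, over any compact subset of $W'$,
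\begin{equation}\label{curv}
|Rm(\omega(t_0))|_{\omega(t_0)}\le e^{C(1+t_0+D)},\qquad t_0=\log s_0.
\end{equation}
\end{prop}

\begin{proof}
Let $e_0=tr_{\bo}\omega_0$. The Chern-Lu inequality gives $(\partial_s-\Delta_{\bo})\log e_0\le Be_0$, where $B\ge0$ depends only on $\omega_0$. Also $\Delta_{\bo}\Phi_s=n-e_0$. For $s\in(s_0-1,s_0]$ put
\[Q=\log e_0+2\log\eta+\log(s-s_0+1)-(B+1)(\Phi_s-\Psi).\]
This function attains its maximum at a point where $\eta>0$. There $(\partial_s-\Delta_{\bo})(Q-(B+1)\Psi)\ge0$, so \eqref{Phi} and \eqref{cut} give
\[0\le-e_0+C\eta^{-2}+(s-s_0+1)^{-1}.\]
Since $|\Phi_s-\Psi|\le D+C$, we obtain $Q\le C(1+D)$. This proves \eqref{metric}. The bound $\bo^n\le Cs^\kappa\omega_0^n$ then gives $\bo\le Cs_0^\kappa e^{CD}\omega_0$, and \eqref{curv} follows from Theorem \ref{SW}.
\end{proof}

The next lemma is a local form of Ko\l odziej's stability estimate. We prove it with an auxiliary Monge-Amp\`ere equation, as in \cite{GL}.

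\begin{lem}\label{stab}
Let $\Psi\le C_1s$ be continuous and psh on $U$. For $K\ge0$ put $E=\{\Psi\ge\Phi_s+K\}$. Then
\[\Psi\le\Phi_s+K+Cs|E|^{1/2n}\qquad\text{on }U',\]
where $C$ also depends on $C_1$.
\end{lem}

\begin{proof}
Take $\epsilon>|E|$ and put $\theta=C_2\epsilon^{1/2n}$, with $C_2\ge1$ to be chosen. We may assume $\theta\le1$, since $\Psi-\Phi_s\le Cs$. Choose a smooth $H\ge1$ on $X$ with $\int H^2\omega_0^n\le C$ and $H\ge\epsilon^{-1/2}$ on $E\cap\operatorname{supp}\eta$. By Yau's theorem there is a K\"ahler metric $\omega'=\bo+\ddb\phi$ with
\[\omega'^n=c'Hs^\kappa\omega_0^n,\qquad c'\ge C^{-1}.\]
Apply Theorem \ref{Kol} to the form $s^{-1}(\omega_0+(s-1)\chi)\le C\omega_0$. Together with \eqref{ST}, it gives $\osc\phi\le Cs$.

Let $w=\Psi-\Phi_s-K-Cs(1-\eta)$, with $C$ so large that $w<0$ where $\eta=0$. Extend $w_+=\max(w,0)$ by zero to $X$. Suppose $w_++\theta\phi$ is maximal at a point where $w>0$. That point lies in $E\cap\operatorname{supp}\eta$, and there $\theta\omega'\le C\bo$ by \eqref{Phi} and \eqref{cut}. Taking determinants gives $\theta^n\epsilon^{-1/2}\le C$, which is false for large $C_2$. So $w_+=0$ at the maximum point, and $w_+\le\theta\osc\phi$ everywhere. Let $\epsilon\to|E|$.
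\end{proof}

\section{Flat fibers, and proofs of Theorem \ref{class} and Corollary \ref{global}}\label{sect:flat}

\begin{prop}\label{structure}
In Theorem \ref{class}, \textup{(c)} implies \textup{(d)}.
\end{prop}

\begin{proof}
Let $r:\mathcal N\to X_y$ be a smooth tubular neighborhood. Choose $W$ Stein and so small that $U\subset\mathcal N$. A connected finite cover $Z\to X_y$ extends to a cover of $\mathcal N$, and so gives a connected cover $\hat U\to U$. Let $\hat f:\hat U\to\hat W$ be the Stein factorization. Then $\hat W$ is normal and Stein, it has a single point $\hat y$ over $y$, and $Z=\hat f^{-1}(\hat y)$. We start with a cover for which $Z$ is a torus.

\emph{Step 1: $\dim Z=m$.} Takegoshi's theorem \cite{Ta} applies to a proper surjection from a connected K\"ahler manifold. It states that the higher direct images of the canonical bundle, twisted by a Nakano semi-positive bundle, vanish in degrees above the relative dimension. A power of $K_{\hat U}$ is trivial, so we may twist by the flat bundle $K_{\hat U}^{-1}$. Hence $H^q(\hat U,\mathcal O)=0$ for $q>m$.

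Suppose $q=\dim Z>m$. The $(0,q)$-part of $r^*(d\bar z_1\wedge\dots\wedge d\bar z_q)$ is $\bar\partial$-closed on $\hat U$, hence $\bar\partial$-exact. Its restriction to the torus $Z$ is not exact, a contradiction.

\emph{Step 2: after a further cover, $Z$ has the volume of a general fiber.} Let $G$ be a fiber of $\hat f$ lying over $W\setminus V$. Since $[\omega_0]=r^*[\omega_0|_Z]$,
\begin{equation}\label{degree}
\deg(r|_G)=\int_G\omega_0^m\Big/\int_Z\omega_0^m>0.
\end{equation}
So $r^*$ is injective on $H^1(Z,\mathbb R)$, and $b_1(G)\ge2m$. As $c_1(G)=0$, the Bochner formula for a Ricci-flat metric shows that $G$ is a torus. The index of $r_*\pi_1(G)$ in $\pi_1(Z)$ is then $\deg(r|_G)$. Pass to the cover defined by this subgroup. The fiber $G$ lifts, and its degree becomes one. All fibers over $W\setminus V$ have the same volume, which now equals that of $Z$.

\emph{Step 3: $\hat f$ is a submersion along $Z$.} Let $\mathcal D$ be a small holomorphic $\kappa$-dimensional disc transversal to $Z$ at a point $x$. After shrinking, $\hat f|_{\mathcal D}$ is a finite map onto a neighborhood of $\hat y$, of some degree $b$. A general fiber close to $Z$ meets $\mathcal D$ transversally and positively in $b$ points. Formula \eqref{degree} also holds for a thin tubular neighborhood whose fiber over $x$ lies in $\mathcal D$. Therefore $b=1$. By normality, $\hat f|_{\mathcal D}$ is biholomorphic. Thus $\hat W$ is smooth at $\hat y$, and $d\hat f_x$ is surjective.

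Finally we shrink $W$. The fibers near $Z$ are small deformations of a torus, hence tori.
\end{proof}

\begin{prop}\label{typeIII}
In Theorem \ref{class}, \textup{(d)} implies \textup{(a)}.
\end{prop}

\begin{proof}
We localize the arguments of \cite{FZ,GTZ,HT}. Work on $\hat U$, shrinking $W$ when needed. Take coordinates $w$ on $\hat W$ and put $\omega_B=\ddb|w|^2$. Along \eqref{nkrf},
\[(\partial_t-\Delta_\omega)(\log tr_\omega\omega_B+|w|^2)\le1-tr_\omega\omega_B.\]
The maximum principle for $\log tr_\omega\omega_B+|w|^2+2\log\eta$ gives $s\,\omega_B\le C\bo$. On each fiber it follows that
\[\frac{\bo^m}{\omega_0^m}=\frac{\bo^m\wedge\omega_B^\kappa}{\omega_0^m\wedge\omega_B^\kappa}\le\frac{Cs^{-\kappa}\bo^n}{\omega_0^n}\le C.\]
By Yau's $C^0$-estimate, $\Phi_s$ has uniformly bounded oscillation on the fibers. Its fiber average $\underline\Phi$ with respect to $\omega_0^m$ satisfies $\ddb\underline\Phi\ge-C\omega_B$. So Proposition \ref{schwarz} applies with $\Psi=\underline\Phi+C|w|^2$ and $D\le C$. We get $\omega_0+s\,\omega_B\le C\bo$. The two sides have comparable volume forms, so
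\begin{equation}\label{equiv}
C^{-1}(\omega_B+s^{-1}\omega_0)\le s^{-1}\bo\le C(\omega_B+s^{-1}\omega_0).
\end{equation}

Over a small ball $B$, the torus fibration is the quotient of $B\times\mathbb C^m$ by the translations $z\mapsto z+\sum_jk_j\lambda_j(w)$, where $k\in\mathbb Z^{2m}$ and the $\lambda_j$ are holomorphic. A point with $|z|\le\sqrt s$ is moved into a fixed compact set by such a translation with $|k|\le C\sqrt s$. Near that point, $\omega_0$ is therefore comparable to $|dw|^2+|dz+\sum k_jd\lambda_j|^2$. Hence $\omega_B+s^{-1}\omega_0$ is uniformly comparable to the Euclidean metric in the coordinates $(w,\zeta)=(w,z/\sqrt s)$, for $|\zeta|\le1$.

By \eqref{equiv}, Theorem \ref{SW} applies in these coordinates to the flow $a\mapsto s^{-1}\bo(as)$, $a\in[\frac12,1]$. At $a=1$ this metric is $\omega(t)$. For large $s$ the set $\{|\zeta|\le\frac12\}$ maps onto each fiber. So the curvature of $\omega(t)$ is bounded near $X_y$.
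\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Clearly (a) implies (b). Proposition \ref{lower} shows that (b) implies (c), and it gives the last assertion. Propositions \ref{structure} and \ref{typeIII} give the remaining implications.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
If the cover exists, Theorem \ref{class} applied to it gives bounded curvature. If some fiber fails (c), the curvature is at least $ce^t$. It remains to construct the cover when all fibers satisfy (d).

A regular fiber is the quotient of $\mathbb C^m$ by a Bieberbach group. The translations in these groups define a local system $\mathcal L$ of vertical real vector fields on $X\setminus f^{-1}(V)$, with stalk $\mathbb Z^{2m}$. On each $\hat U$ it is commensurable with the lattice of the torus fibers. So $\mathcal L$ extends to a local system of smooth vector fields on $X$, with finite monodromy near each fiber.

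Pass to a finite cover on which $\mathcal L/3\mathcal L$ is constant. Finite subgroups of $GL(2m,\mathbb Z)$ inject modulo $3$, so $\mathcal L$ is now constant near each fiber. There the real torus $\mathcal L_{\mathbb R}/\mathcal L$ acts locally freely, and its orbits are the fibers. Thus $X_y=\mathcal L_{\mathbb R}/\mathcal L_y$, where $\mathcal L_y\supset\mathcal L$ is a lattice that equals $\mathcal L$ for general $y$.

Averaging $\omega_0$ over these local actions gives a closed invariant $2$-form $\varpi$ on $X$ which is nondegenerate on the fibers. By Cartan's formula, $\iota_\lambda\varpi$ is closed and $\varpi(\lambda,\lambda')$ is constant, for local sections $\lambda,\lambda'$ of $\mathcal L$. Hence the $\varpi$-orthogonal projection to the vertical directions is a closed $\mathcal L_{\mathbb R}$-valued $1$-form. Its class in $H^1(X,\mathcal L_{\mathbb R})$ restricts on each fiber to the inclusion $\pi_1(X_y)=\mathcal L_y\to\mathcal L_{\mathbb R}$.

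These restriction conditions are affine-linear and defined over $\mathbb Q$. So they are also satisfied by a class in $H^1(X,\frac1k\mathcal L)$ for some integer $k\ge1$. Its image in $H^1(X,\frac1k\mathcal L/\mathcal L)$ is a torsor, hence a finite covering of $X$. In a connected component of this covering, every fiber is the orbit $\mathcal L_{\mathbb R}/\mathcal L$. All fibers therefore have the same volume. Step 3 of Proposition \ref{structure} shows that the fibration is a submersion onto a manifold.
\end{proof}

\section{Potential estimates on degenerating fibers}\label{sect:fiber}

Fix a nonconstant homogeneous polynomial $h$ that vanishes on $V$ but not on all of $Y$. Put
\[Y^\circ=Y\setminus\{h=0\},\qquad X^\circ=f^{-1}(Y^\circ),\qquad\ell=-\log|h|_{FS},\]
and scale $h$ so that $\ell\ge1$. On $Y^\circ$, the form $\ddb\ell$ is a constant multiple of $\chi$. In this section $M=X_y$ with $y\in Y^\circ$, and $v_0=\int_M\omega_0^m$. All constants are independent of $y$. Statements about $M$ are trivial when $m=0$.

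The function $J=\chi^\kappa\wedge\omega_0^m/\omega_0^n$ is locally comparable to the sum of the squared moduli of the $\kappa\times\kappa$ minors of $df$. These minors have no common zero in $X^\circ$, so the Nullstellensatz gives
\begin{equation}\label{J}
e^{-C\ell}\le J\le C.
\end{equation}
By the implicit function theorem, every point of $M$ is the center of a holomorphic coordinate ball in $M$ of radius $r_y=e^{-C\ell(y)}$, on which $\omega_0$ is uniformly comparable to the Euclidean metric. As $M$ has fixed volume, it is covered by at most $e^{C\ell}$ concentric balls of radius a small multiple of $r_y$. Chaining their Poincar\'e inequalities along the connected manifold $M$ gives
\begin{equation}\label{poinc}
\inf_{a\in\mathbb R}\int_M|g-a|\,\omega_0^m\le e^{C\ell}\int_M|\nabla g|\,\omega_0^m.
\end{equation}

For families over a disc, estimates related to the next lemma appear in \cite{DGG,Li,CaoJ}. We need a base of any dimension, with no condition on the singular fibers.

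\begin{lem}\label{skoda}
There is $\alpha>0$ such that every $\omega_0$-psh function $u$ on $M$ satisfies
\[\int_Me^{\alpha(\sup u-u)}\omega_0^m\le e^{C\ell(y)}.\]
\end{lem}

\begin{proof}
By regularization we may assume that $u$ is smooth. Multiplying $\Delta u+m\ge0$ by $\min((u-a)_+,L)$ and integrating gives
\begin{equation}\label{energy}
\int_{\{a<u<a+L\}}|\nabla u|^2\omega_0^m\le CL\qquad(a\in\mathbb R,\ L>0).
\end{equation}

\emph{Step 1: uniform branched covers.} By Bishop's theorem \cite{Bi}, the Hausdorff closure of $\{X_y:y\in Y^\circ\}$ is a compact family of analytic sets of pure dimension $m$. Let $Z$ belong to this family and let $x\in Z$. Choose generic coordinates centered at $x$, so that $x$ is isolated in $Z\cap\{z_I=0\}$ for every set $I$ of $m$ indices. For each $I$ choose balls $B_I$ and $B_I'$, in the variables $z_I$ and in the remaining variables, such that $Z$ misses $\overline{3B_I}\times\partial B_I'$. Finitely many sets of the form $\bigcap_I(B_I\times B_I')$ cover $Z$. Both properties persist for Hausdorff-close sets.

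By compactness we obtain a finite list of charts with the following property. For each $M$, some of them give branched covers $p:M\cap(3B\times B')\to3B\subset\mathbb C^m$ such that
\begin{equation}\label{cover}
\int_Mg\,\omega_0^m\le C\sum_p\int_{p^{-1}(B)}g\,p^*dV\qquad\text{for all }g\ge0.
\end{equation}
Also $p^*\omega_E\le C\omega_0$, so the degrees of these covers are uniformly bounded.

\emph{Step 2: $u$ concentrates near finitely many values.} Fix $p$, and let $\zeta$ be a fixed smooth potential of $\omega_0$ on its chart. Let $w_1\ge\dots\ge w_q$ be the values of the psh function $u+\zeta$ on the fibers of $p$, counted with multiplicity. The $w_j$ are continuous on $3B$ and locally Lipschitz off the branch locus. That locus has real codimension at least two, so they lie in $W^{1,2}$. By \eqref{energy},
\[\int_{\{a<w_j<a+L\}}|\nabla w_j|^2dV\le CL\qquad(L\ge1).\]
Let $a_j$ be a median of $w_j$ on $2B$. Apply the Sobolev-Poincar\'e inequality, with an exponent $b>2$, to $\min((w_j-a_j)_\pm,L)$. It shows that $\{|w_j-a_j|>L\}\cap2B$ has measure at most $CL^{-b/2}$. Hence
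\begin{equation}\label{L1}
\|w_j-a_j\|_{L^1(2B)}\le C.
\end{equation}

Off the branch locus, $w_1+\dots+w_j$ is the maximum of the sums over $j$ sheets. So it is psh there, and by continuity it is psh on $3B$. By \eqref{L1} and Skoda's uniform integrability theorem, the functions $\sum_{i\le j}(w_i-a_i)$ are uniformly exponentially integrable on $B$. Taking differences, so are the functions $w_j-a_j$.

Let $\mathcal S$ be the set of all $a_j$, for all $p$. It has bounded cardinality. By \eqref{cover} and \eqref{L1}, there is $\alpha>0$ such that
\begin{equation}\label{conc}
\int_Me^{\alpha\operatorname{dist}(u,\mathcal S)}\omega_0^m\le C,\qquad\int_{\{|u-a|\le C\}}\omega_0^m\ge C^{-1}\quad\text{for each }a\in\mathcal S.
\end{equation}

\emph{Step 3: these values are close to each other.} Suppose two consecutive elements of $\mathcal S$ differ by a large number $\Gamma$. Let $a$ be their midpoint, and put $g=\min((u-a)_+,1)$. By \eqref{conc}, each of $\{g=0\}$ and $\{g=1\}$ has volume at least $C^{-1}$, while $\{a<u<a+1\}$ has volume at most $Ce^{-\alpha\Gamma/2}$. Then \eqref{poinc}, \eqref{energy} and the Cauchy-Schwarz inequality give $C^{-1}\le e^{C\ell}e^{-\alpha\Gamma/4}$. So $\Gamma\le C\ell$.

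It follows that $\int_Me^{\alpha|u-a|}\omega_0^m\le e^{C\ell}$ for any $a\in\mathcal S$. The submean inequality on a coordinate ball of radius $r_y$, together with Jensen's inequality, gives $\sup u\le a+C\ell$. The lemma follows.
\end{proof}

Write $f_*\Omega=F\chi^\kappa$ on $Y^\circ$, and disintegrate $\Omega$ into $f_*\Omega$ and probability measures $\mu_y$ on the fibers. By \eqref{J},
\begin{equation}\label{F}
C^{-1}\le F\le e^{C\ell},\qquad\mu_y\le e^{C\ell}\omega_0^m.
\end{equation}
Following \cite{ST12}, let $\omega_{SF}=\omega_0+\ddb\rho$ be the smooth form on $X^\circ$ whose restriction to each $M$ is the Ricci-flat metric, with volume form $v_0\mu_y$. We normalize $\rho$ by $\sum_{j=0}^m\int_M\rho\,\omega_{SF}^j\wedge\omega_0^{m-j}=0$. Then
\[T:=\frac{f_*\omega_{SF}^{m+1}}{(m+1)v_0}=\frac{f_*\omega_0^{m+1}}{(m+1)v_0}\ge0.\]
The Weil-Petersson form is $\omega_{WP}=\chi-\ddb\log f_*\Omega\ge0$. Let $\Delta_M$ be the Laplacian of $\omega_{SF}|_M$.

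\begin{lem}\label{osc}
For all $s\ge1$ we have $\osc_M\bar\varphi\le C\ell$ and $|\rho|\le C\ell$. Moreover, if $\Delta_Mg\le1$, then $g\ge\int_Mg\,d\mu_y-C\ell$.
\end{lem}

\begin{proof}
Let $\nu\le e^{C\ell}\omega_0^m$ be a smooth probability measure on $M$. Lemma \ref{skoda} and Jensen's inequality give $\int e^{\alpha(\sup u-u)/\ell}d\nu\le C$ for all $\omega_0$-psh $u$. Applying Theorem \ref{Kol} to $\omega_0/\ell$, we obtain
\begin{equation}\label{MA}
(\omega_0+\ddb\phi)^m=v_0H\nu,\quad\|H\|_{L^2(\nu)}\le2\qquad\Longrightarrow\qquad\osc_M\phi\le C\ell.
\end{equation}
By \eqref{F} this applies to $\rho$, which vanishes somewhere on $M$ by its normalization. It also applies to $\bar\varphi$, since by \eqref{ST} and \eqref{J},
\[\frac{\bo^m|_M}{\omega_0^m|_M}=\frac{\bo^m\wedge\chi^\kappa}{J\omega_0^n}\le e^{C\ell}.\]

Next we bound the diameter $R$ of $(M,\omega_{SF})$, using an idea from \cite{FGS}. Fix a large integer $k=k(m)$. There are $k$ disjoint closed balls of radius $R/3k$, and one of them, centered at $x$ say, has $\mu_y$-measure at most $1/k$. Choose a smooth $H>0$ with $\int H\,d\mu_y=1$, $\|H\|_{L^2(\mu_y)}\le2$, and $H\ge\sqrt k/3$ on this ball. Solve $(\omega_{SF}+\ddb\phi)^m=H\omega_{SF}^m$ on $M$. By \eqref{MA}, $\osc\phi\le C\ell$.

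On the ball, $\Delta_M\phi\ge m(H^{1/m}-1)\ge1$. By Laplacian comparison, $\phi-C^{-1}d(x,\cdot)^2$ is subharmonic there. The maximum principle gives $R^2\le C\osc\phi\le C\ell$.

Under $Ric\ge0$, the Green function with mean zero, taken with respect to the normalized volume, is at least $-C(m)R^2$ \cite[Theorem 3.2]{BM}. Green's formula now gives the last assertion.
\end{proof}

For a tangent vector $\partial_w$ of $Y^\circ$, let $\xi$ be its lift that is $\omega_{SF}$-orthogonal to the fibers. We identify real $(1,1)$-forms with Hermitian forms. Then $\mathfrak c=\omega_{SF}(\xi,\bar\xi)$ is a function on $M$. In the next lemma, forms on the base are evaluated on $(\partial_w,\partial_{\bar w})$. The first inequality is Choi's \cite{Ch}, with the Green function bounded by Lemma \ref{osc}.

\begin{lem}\label{horizontal}
We have $\mathfrak c\ge T-C\ell\,\omega_{WP}$. If $g$ is smooth on $X^\circ$ and $G(y)=\int_Mg\,d\mu_y$, then
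\[\ddb G\ge\int_M\ddb g(\xi,\bar\xi)\,d\mu_y-(\osc_Mg)\,\omega_{WP}.\]
\end{lem}

\begin{proof}
Restrict the family to a holomorphic curve with coordinate $w$. We have $\int\mathfrak c\,d\mu_y=T$. Schumacher's formula \cite{Sch}, in the Ricci-flat form of \cite{Ch}, reads
\begin{equation}\label{schum}
\Delta_M\mathfrak c=\omega_{WP}-|\bar\partial\xi|_M|^2.
\end{equation}
So the first inequality follows from Lemma \ref{osc}.

Let $g_{\alpha\bar\beta}$ be the fiber components of $\omega_{SF}$, and write $\xi=\partial_w+a^\alpha\partial_\alpha$. Since $\iota_\xi\omega_{SF}=\sqrt{-1}\,\mathfrak c\,d\bar w$, the Lie derivative of $\omega_{SF}$ along $\xi$ vanishes on the fibers. Hence $\partial_w\partial_{\bar w}G=\int\bar\xi\xi g\,d\mu_y$.

The closedness of $\omega_{SF}$ gives $\bar\xi(a^\alpha)=-g^{\bar\beta\alpha}\partial_{\bar\beta}\mathfrak c$, as one checks in coordinates with $a^\alpha=0$ at a given point. Integrating by parts,
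\[\partial_w\partial_{\bar w}G=\int_M\ddb g(\xi,\bar\xi)\,d\mu_y+\int_M(g-\sup\nolimits_Mg)\,\Delta_M\mathfrak c\,d\mu_y.\]
By \eqref{schum}, the last term is at least $-(\osc_Mg)\,\omega_{WP}$.
\end{proof}

\begin{lem}\label{barrier}
There are a smooth function $\beta$ on $Y^\circ$ and a number $\gamma>0$ such that
\[\beta\le-\ell,\qquad\int_Xe^{-\gamma\beta}\omega_0^n<\infty,\qquad T+\omega_{WP}\le C\chi+\ddb\beta.\]
\end{lem}

\begin{proof}
The Gauss equation gives $Ric(\chi)\le C\chi$ on $Y^\circ$. So $\omega_{WP}\le C\chi-\ddb\log F$.

Take a projective resolution $Y'\to Y$ and a modification $X'\to X$ with a morphism $X'\to Y'$, both isomorphisms over $Y^\circ$. Pushing $\omega_0^{m+1}$ forward from $X'$ extends $T$ to a closed positive current on $Y'$. Write it as $\theta+\ddb\beta_1$, with $\theta$ smooth and $\beta_1$ quasi-psh. There is an effective exceptional divisor $E$ with $-E$ relatively ample. For a suitable metric on $\mathcal O(E)$ we therefore have $\theta\le C\chi+C\ddb\log|s_E|^2$ on $Y^\circ$. Put
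\[\beta=\beta_1+C\log|s_E|^2-\log F-\ell-C',\]
with $C'$ large. The first and third properties follow, using \eqref{F}. The second follows from \eqref{F} and Skoda's theorem on $X'$.
\end{proof}

Chebyshev's and Jensen's inequalities now give, for coordinate balls of radius $r\le\frac12$ in a fixed atlas of $X$,
\begin{equation}\label{tail}
|\{-\beta>L\}|\le Ce^{-\gamma L},\qquad\frac1{\operatorname{Vol}B(x,r)}\int_{B(x,r)}(-\beta)\,dV\le C\log\frac1r.
\end{equation}

\section{Blow-up rate estimates and proof of Theorem \ref{upper}}\label{sect:rate}

Song-Tian \cite{ST12} constructed a continuous $\chi$-psh function $\varphi_\infty$ on $Y$, smooth on $Y^\circ$, such that $\omega_{can}=\chi+\ddb\varphi_\infty$ is K\"ahler on $Y^\circ$ and
\[\binom n\kappa v_0\,\omega_{can}^\kappa=e^{\varphi_\infty}f_*\Omega.\]
By Lee-Tosatti-J.~Zhang \cite[Theorem 3.1]{LTZ}, $\varphi_\infty$ is H\"older continuous with respect to the Fubini-Study distance. Hence $\varphi_\infty\circ f$ is H\"older continuous on $(X,\omega_0)$.

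Put $u=\bar\varphi-(s-1)\varphi_\infty$. It is continuous on $X\times[1,\infty)$, it vanishes at $s=1$, and $|u|\le Cs$. On $X^\circ$, \eqref{flow} becomes
\begin{equation}\label{ueq}
\bo=\omega_{SF}+(s-1)\omega_{can}+\ddb(u-\rho),\qquad\partial_su=\log\frac{\bo^n}{\binom n\kappa(s\,\omega_{can})^\kappa\wedge\omega_{SF}^m}.
\end{equation}

\begin{prop}\label{rate}
We have $|u|\le C(1+t)^2$ on $X$, and therefore $|\varphi(t)-\varphi_\infty|\le C(1+t)^2e^{-t}$. If $\omega_{WP}\equiv0$, the factor $(1+t)^2$ can be replaced by $1+t$.
\end{prop}

\begin{proof}
Subtracting $C\varphi_\infty$ and a constant from $\beta$, we may replace $\chi$ by $\omega_{can}$ in Lemma \ref{barrier}. By Section \ref{sect:fiber}, there is $C_0\ge1$ such that
\begin{gather*}
|u|\le C_0s,\qquad|\rho|\le C_0\ell,\qquad\osc_M(u-\rho)\le C_0\ell,\\
\mathfrak c\ge-C_0\ell\,\omega_{WP},\qquad T+\omega_{WP}\le C_0\omega_{can}+\ddb\beta.
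\end{gather*}
Fix $S\ge e$ and let $D=\sup_{X\times[1,S]}|u|$. Put $\Lambda=2C_0(1+\sqrt D)$, or $\Lambda=2C_0$ if $\omega_{WP}\equiv0$. In either case,
\begin{equation}\label{confine}
\Lambda\ell\le D+C_0\ell\qquad\Longrightarrow\qquad C_0\ell\,\omega_{WP}\le\Lambda\,\omega_{WP}.
\end{equation}
Indeed, the hypothesis gives $\ell\le2D/\Lambda$, and $2C_0D\le\Lambda^2$ in the first case. Let $A=3\kappa(C_0+1)$.

\emph{Step 1: upper barrier.} On $Y^\circ$ define
\[G=\int_M(u-\rho)\,d\mu_y,\qquad\Sigma=\int_M\bo(\xi,\bar\xi)\,d\mu_y.\]
Thus $\Sigma$ is a positive $(1,1)$-form. The determinant of $\bo$ is at most the product of the determinants of its horizontal and vertical blocks. Integrate \eqref{ueq} over $M$. The vertical block contributes $\int\log(\bo^m/\omega_{SF}^m)\,d\mu_y$, which is nonpositive by Jensen's inequality. The concavity of $\log\det$ then gives
\begin{equation}\label{sub}
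\partial_sG\le\log\frac{\Sigma^\kappa}{(s\,\omega_{can})^\kappa}.
\end{equation}
Lemma \ref{horizontal}, applied to $u-\rho$, gives
\begin{equation}\label{Sigma}
\Sigma\le(s-1)\omega_{can}+\ddb G+T+C_0\ell\,\omega_{WP}.
\end{equation}

Consider $P=G+\Lambda\beta-A\Lambda\log s$ on $Y^\circ\times[1,S]$. It is nonpositive at $s=1$, and $P\le D+C_0\ell-\Lambda\ell$. If $P$ is positive somewhere, it therefore has a positive maximum at a point where $s>1$ and \eqref{confine} applies. There $\ddb G\le-\Lambda\ddb\beta$, so \eqref{Sigma} gives $\Sigma\le(s+C_0\Lambda)\omega_{can}$. By \eqref{sub},
\[A\Lambda/s\le\partial_sG\le\kappa C_0\Lambda/s,\]
a contradiction. So $P\le0$. Since $|u-G|\le2C_0\ell$, we get $u\le C\Lambda(\log S-\beta)$.

\emph{Step 2: lower barrier.} Consider $P'=u-\rho-\Lambda\beta+A\Lambda\log s$ on $X^\circ\times[1,S]$, and put $s_1=2(C_0+1)\Lambda$. We have $P'\ge-D-C_0\ell+\Lambda\ell$ everywhere, and $P'\ge-C_0s_1$ for $s\le s_1$.

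Suppose $\inf P'<-C_0s_1$. Then the infimum is attained at a point where $s>s_1$ and \eqref{confine} applies. There $\ddb(u-\rho)\ge\Lambda\ddb\beta$, so
\[\bo\ge\omega_{SF}+\Lambda\omega_{WP}+(s-s_1/2)\,\omega_{can}.\]
The right side is block diagonal in the horizontal and vertical directions, and $\mathfrak c+\Lambda\omega_{WP}\ge0$. By \eqref{ueq},
\[-A\Lambda/s\ge\partial_su\ge\kappa\log(1-s_1/2s)\ge-\kappa s_1/s,\]
again a contradiction. Together with Step 1, we have proved
\begin{equation}\label{weighted}
|u|\le C\Lambda(\log S-\beta)\qquad\text{on }X^\circ\times[1,S].
\end{equation}

\emph{Step 3: removing the weight.} Cover $X$ by finitely many sets $U'$ as in Section \ref{sect:basic}. On $U$ we have $u=\Phi_s-\Psi$, where $\Psi=(s-1)(\sigma+\varphi_\infty)$ is continuous and psh. By H\"older continuity there is a fixed $b$ such that $\Psi$ has oscillation at most $C$ on balls of radius $r=S^{-b}$, for all $s\le S$. The submean inequality for the $\omega_0$-psh function $\Phi_s$ shows that $u(x)$ exceeds the average of $u$ over $B(x,r)$ by at most $C$. By \eqref{weighted} and \eqref{tail}, $u\le C\Lambda\log S$.

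The same two estimates show that $\{-u\ge C\Lambda\log S\}$ has measure at most $CS^{-2n}$ when $C$ is large. Lemma \ref{stab} then gives $-u\le C\Lambda\log S$ everywhere.

Thus $D\le C\Lambda\log S$. In general this reads $D\le C(1+\sqrt D)\log S$, so $D\le C(\log S)^2$. If $\omega_{WP}\equiv0$, it reads $D\le C\log S$.
\end{proof}

At a quotient singularity we can instead regularize on the base, as in the proofs of H\"older estimates on manifolds \cite{DDGHKZ}.

\begin{prop}\label{quotient}
Suppose $y$ is a smooth point or a quotient singularity of $Y$. Then there is a neighborhood of $X_y$ on which, for every $s\ge2$, some continuous psh function $\Psi$ satisfies $|\Phi_s-\Psi|\le C\log s$.
\end{prop}

\begin{proof}
Write $W=B_1/\mathcal G$, where $B_1\subset\mathbb C^\kappa$ is the unit ball and $\mathcal G$ is a finite unitary group. Let $q:B_1\to W$ be the quotient map. We may assume that $s$ is large.

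The fiber average $\underline\Phi=v_0^{-1}f_*(\Phi_s\omega_0^m)$ satisfies $\ddb\underline\Phi\ge-(m+1)T$. By Lemmas \ref{barrier} and \ref{osc}, the function
\[\psi=\underline\Phi+(m+1)\beta+C\sigma\]
is psh on $W\cap Y^\circ$ and satisfies
\begin{equation}\label{psi}
\psi\le Cs,\qquad|\Phi_s-\psi|\le-C\beta.
\end{equation}
So $\psi\circ q$ extends to an invariant psh function on $B_1$. It is at least $-Cs$ at a fixed point, so its $L^1(B_{3/4})$-norm is at most $Cs$. Let $\Psi$ be its convolution with a radial kernel at scale $\delta=s^{-b}$. Then $\Psi$ is invariant and psh, and on $B_{1/2}$,
\[\psi\le\Psi\le Cs,\qquad\|\Psi-\psi\|_{L^1}\le Cs\delta,\qquad|\nabla\Psi|\le Cs\delta^{-2\kappa-1}.\]
We regard $\Psi$ as a continuous psh function on $f^{-1}(q(B_{1/2}))$.

Put $L=(2n/\gamma)\log s$. By \eqref{tail}, $|\{-\beta>L\}|\le Cs^{-2n}$. Off this set we have $\ell\le L$, hence $\omega_0^n\le e^{CL}\chi^\kappa\wedge\omega_0^m$ by \eqref{J}. So the part of $\{\Psi\ge\psi+1\}$ off this set has measure at most $Ce^{CL}s\delta$. Fix $b$ so large that this is at most $Cs^{-2n}$. By \eqref{psi}, $\Psi<\Phi_s+C\log s$ outside a set of measure $Cs^{-2n}$. Lemma \ref{stab} gives $\Psi\le\Phi_s+C\log s$ on a fixed smaller neighborhood of $X_y$.

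For the reverse bound, the \L ojasiewicz inequality gives $\gamma'>0$ such that
\[\min_{g\in\mathcal G}|z-gz'|\le C|q(z)-q(z')|^{\gamma'}\qquad\text{on }B_{1/2}.\]
Hence, for a fixed $b'$, the function $\Psi$ has oscillation at most $1$ on balls in $X$ of radius $s^{-b'}$. By \eqref{psi}, $\Phi_s\le\Psi-C\beta$. The submean inequality on these balls, together with \eqref{tail}, gives $\Phi_s\le\Psi+C\log s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
It suffices to treat $s=e^t\ge2$. Apply \eqref{curv} with $\Psi=(s-1)(\sigma+\varphi_\infty)$, on finitely many neighborhoods covering $X$. Proposition \ref{rate} then gives \eqref{quasi} and case (i). Case (ii) follows from \eqref{curv} and Proposition \ref{quotient}.

If $\kappa=1$, then $Y$ is smooth. By Nakayama \cite{Na}, $(Y,\Delta)$ is klt for some effective $\mathbb Q$-divisor $\Delta$. If $\kappa=2$, it follows that $Y$ has only quotient singularities \cite[Chapter 4]{KM}. Finally, if $n\le3$, then either $\kappa\le2$ or $\kappa=n$.
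\end{proof}

\begin{proof}[Proof of Corollary \ref{relative}]
If $X_y$ is a finite \'etale quotient of a torus, every solution has bounded curvature near $X_y$, by Theorem \ref{class}. Otherwise the same theorem gives $\tau(t)\ge ce^t$, that is, $t\le C+\log\tau(t)$. Substituting this into Theorem \ref{upper} gives both bounds.
\end{proof}

\end{document}
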